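\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,bm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}
\newcommand{\pr}{\mathsf{P}}
\newcommand{\ep}{\mathsf{E}}
\newcommand{\Cov}{\mathsf{Cov}}
\newcommand{\Var}{\mathsf{Var}}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pf}[1]{\par\medskip\noindent{\bf #1}\ }
\newcommand{\done}{\hfill$\Box$\par\medskip}

\begin{document}

\title{\bf Coupling inequalities and a Koml\'os--Major--Tusn\'ady type theorem for strongly Rayleigh random fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The law of the iterated logarithm for a negatively associated field degenerates when the asymptotic variance is zero. This happens for uniform spanning trees, the Ginibre process and free fermions. These examples are strongly Rayleigh. We prove that the partial sums $S_{\bm n}$ of every strongly Rayleigh field on $\N^d$ with bounded means can be coupled with those of a Gaussian field having the same means and covariances, with almost sure error $O((\log|\bm n|)^{d+3/2})$. No stationarity, rate of decay of correlations or lower bound on the variance is assumed. The result follows from a dimension-free coupling inequality for linear images of strongly Rayleigh vectors, which fails under negative association alone. As an application we find the exact almost sure size of the sums over cubes in degenerate cases. For the three examples above, a single logarithm replaces the iterated one.

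\vskip2mm\noindent{\bf Abbreviated Title:} KMT for Strongly Rayleigh Fields
\end{abstract}

\section{Introduction and the strong approximation theorem}

Random variables $X_1,\ldots,X_n$ are called negatively associated when any two bounded non-decreasing functions of disjoint groups of them have a non-positive covariance (Joag-Dev and Proschan 1983). Most of the standard discrete examples satisfy a stronger condition, due to Borcea, Br\"and\'en and Liggett (2009). A random vector $\xi\in\{0,1\}^n$ is called \emph{strongly Rayleigh} if
\begin{equation}\label{SR}
\ep\, z_1^{\xi_1}\cdots z_n^{\xi_n}\ne0\qquad\text{whenever }\im z_1>0,\ldots,\im z_n>0 .
\end{equation}
In order to include counts of points, we use the same name for a vector of sums of such $\xi_j$ over disjoint sets of indices, and for any limit of these vectors in distribution and in the first two moments. We call a field strongly Rayleigh when all its finite subfamilies are.

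Borcea, Br\"and\'en and Liggett showed that (\ref{SR}) implies negative association. They verified it for determinantal measures with Hermitian kernels, for weighted spanning trees, for independent Bernoulli variables conditioned on their sum, and for the symmetric exclusion process started from a product measure. The numbers of points of a Hermitian determinantal process in disjoint sets give another example (Lemma \ref{dpp}). Central limit theorems for a fixed number of linear statistics are due to Soshnikov (2002) in the determinantal case, and to Ghosh, Liggett and Pemantle (2017) and Michelen and Sahasrabudhe (2019) in the strongly Rayleigh case. Pemantle and Peres (2014) obtained concentration inequalities.

For $\bm n=(n_1,\ldots,n_d)\in\N^d$ put $|\bm n|=n_1\cdots n_d$ and $S_{\bm n}=\sum_{\bm k\le\bm n}X_{\bm k}$, the order being coordinatewise. Let $\bm 1=(1,\ldots,1)$ and $\log x=\ln(x\vee e)$. We write $\|\cdot\|$ for the Euclidean and operator norms and $\|\cdot\|_p$ for the $L^p$ norm. Constants $C$ are absolute and constants $C_d$ depend on $d$ alone; both may change from line to line. Extending the one-dimensional theorem of Shao and Su (1999), Zhang (2006) obtained the following law of the iterated logarithm.

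\medskip\noindent{\bf Theorem A}\ {\it Suppose that $d\ge2$ and that the variables $X_{\bm k}$, $\bm k\in\N^d$, are centered, identically distributed and negatively associated, with $\Cov(X_{\bm i},X_{\bm j})=\Upsilon(\bm j-\bm i)$. Put $\sigma^2=\sum_{\bm j\in\mathbb Z^d}\Upsilon(\bm j)$. If $\ep X_{\bm 1}^2(\log|X_{\bm 1}|)^{d-1}/\log\log|X_{\bm 1}|<\infty$, then
$$
\limsup_{\min_s n_s\to\infty}\frac{S_{\bm n}}{(2d|\bm n|\log\log|\bm n|)^{1/2}}=\sigma\quad a.s.
$$}

Behind such a law lies the question of how closely the whole field of partial sums follows a Gaussian field. For an i.i.d.\ sequence with an exponential moment, Koml\'os, Major and Tusn\'ady (1975, 1976) obtained the error $O(\log n)$. Multiparameter versions under independence or mixing were given by Tusn\'ady (1977), Rio (1993) and Dedecker, Merlev\`ede and Rio (2014), among others. Balan (2005) treated positively associated fields, and Bulinski and Shashkin (2006) a class which includes negatively associated ones. These last two papers give an error $|\bm n|^{1/2-\epsilon}$ for some $\epsilon>0$. They require a rate of decay of the covariances, a variance of the order of the volume, and a restriction on the shape of the rectangle.

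The variance condition excludes many of the best known examples. A stationary determinantal process whose kernel is a projection has $\sigma=0$, and Theorem A does not identify the size of its fluctuations. Our main theorem needs none of these conditions, and its error is a power of the logarithm.

\begin{theorem}\label{main}
Let $d\ge1$ and let $\{X_{\bm k};\bm k\in\N^d\}$ be a strongly Rayleigh field. It can be defined on one probability space with a Gaussian field $\{Y_{\bm k};\bm k\in\N^d\}$ having the same means and covariances, in such a way that the sums $T_{\bm n}=\sum_{\bm k\le\bm n}Y_{\bm k}$ satisfy
\begin{equation}\label{mainp}
\|S_{\bm n}-T_{\bm n}\|_p\le C4^d\sqrt p\,(p+\log\ep S_{\bm n})\prod_{s=1}^d\log n_s
\end{equation}
for all $\bm n\in\N^d$ and $p\ge2$. If $\sup_{\bm k}\ep X_{\bm k}<\infty$, then
\begin{equation}\label{mainas}
S_{\bm n}-T_{\bm n}=O\big((\log|\bm n|)^{d+3/2}\big)\quad a.s.\quad\text{as }|\bm n|\to\infty .
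\end{equation}
\end{theorem}

There is a version for point processes, uniform over all kernels. It applies, for instance, to the eigenvalues of a complex Ginibre matrix or of a random normal matrix with any confining potential.

\begin{theorem}\label{cont}
Consider a determinantal point process on $\R^d$ whose kernel is a self-adjoint operator $0\le K\le I$ on $L^2(\R^d)$ with trace $n\in(0,\infty)$. Let $S(\bm t)$ be the number of points which are $\le\bm t$. There is a coupling with a continuous Gaussian field $T(\bm t)$, having the same mean and covariance, such that for all $x\ge0$,
$$
\pr\Big(\sup_{\bm t\in\R^d}|S(\bm t)-T(\bm t)|>C_d(\log n)^d(x+\log n)^{3/2}\Big)\le e^{-x}.
$$
\end{theorem}

Now suppose that the field in Theorem \ref{main} is weakly stationary and not constant, and put $V_N=\Var\,S_{N\bm 1}$. Then $V_N\ge V_1N^{d-1}$ by Lemma \ref{shell}. So for $d\ge2$ the error in (\ref{mainas}) is negligible on cubes, whether or not $\sigma=0$. This leads to the following laws.

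\begin{theorem}\label{lil}
Let $\{X_{\bm k};\bm k\in\N^d\}$ be a weakly stationary strongly Rayleigh field.

{\rm(i)} If $d\ge1$ and $V_N$ is regularly varying with index $\alpha>d-1$, then
$$
\limsup_{N\to\infty}\frac{S_{N\bm 1}-\ep S_{N\bm 1}}{(2V_N\log\log N)^{1/2}}=1\quad a.s.
$$

{\rm(ii)} If $d\ge2$ and $V_N\sim cN^{d-1}(\log N)^\beta$ with $c>0$ and $0\le\beta\le1$, then
$$
\limsup_{N\to\infty}\frac{S_{N\bm 1}-\ep S_{N\bm 1}}{(V_N\log N)^{1/2}}=1\quad a.s.
$$
\end{theorem}

We have $\sigma=0$ in (i) when $\alpha<d$, and always in (ii). By (\ref{phi}) below, (ii) applies with $\beta=0$ to every non-constant field with $\sigma=0$ and $\sum\|\bm j\|\,|\Upsilon(\bm j)|<\infty$. One example is the field of counts of the infinite Ginibre process in unit squares. Another is the number of edges leaving $\bm k$ in the positive directions in the uniform spanning forest of $\mathbb Z^d$, for which $\Upsilon(\bm j)=O(\|\bm j\|^{-2d})$ by the transfer current theorem of Burton and Pemantle (1993). Free fermions whose kernel is a product of sine kernels have $\beta=1$.

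Negative association is not enough for (\ref{mainp}). Indeed, $n$ fair coins conditioned on $|S_n-n/2|\le\sqrt n$ are negatively associated (Pemantle 2000, Theorem 2.7). Their normalized sum tends to a truncated normal law, so $\|S_n-T_n\|_2$ is at least of order $\sqrt n$ in every coupling. Also, the error in (\ref{mainas}) cannot be $o(\log|\bm n|)$, even for independent coins (Cs\"org\H o and R\'ev\'esz 1981, Chapter 2). We do not claim that the exponent $d+3/2$ is optimal.

The main step is a coupling inequality which does not depend on the dimension (Theorem \ref{coup}). To prove it we reveal the field gradually by the stochastic localization of Eldan (2013). This method was applied to negatively dependent measures by Eldan and Shamir (2022), and to Gaussian approximation of independent sums by Eldan, Mikulincer and Zhai (2020). The latter use independence to concentrate the quadratic variation of the resulting martingale. Here we instead multiply the increments by a random matrix which makes the total quadratic variation exactly deterministic. The cost of this correction is controlled by an inequality for third cumulants (Lemma \ref{fisher}) and a matrix inequality (Lemma \ref{lyap}). Section 2 contains these inequalities, and Section 3 derives Theorems \ref{main}--\ref{lil} from them.

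\section{Cumulant inequalities and coupling inequalities}

We begin with two results of Borcea, Br\"and\'en and Liggett (2009, Theorems 4.9 and 4.2).

\begin{lemma}\label{bbl}
A strongly Rayleigh vector in $\{0,1\}^n$ is negatively associated. It has the law of the first $n$ coordinates of a strongly Rayleigh vector in $\{0,1\}^{2n}$ whose coordinates have a constant sum.
\end{lemma}

Let $\mu$ be a strongly Rayleigh law on $\{0,1\}^n$ under which the sum of the coordinates is constant, but no single coordinate is. For $y\in\R^n$ let $\mu_y$ be the probability measure proportional to $e^{y^\top x}\mu(x)$. It satisfies (\ref{SR}) as well. Denote its mean by $a=a(y)$ and its covariance matrix by $\Sigma=\Sigma(y)$. For $j\ne k$ put $w_{jk}=-\Sigma_{jk}\ge0$. The rows of $\Sigma$ sum to zero, so
\begin{equation}\label{lap}
\theta^\top\Sigma\theta=\sum_{j<k}w_{jk}(\theta_j-\theta_k)^2\le2\sum_j\Sigma_{jj}\theta_j^2,\qquad\theta\in\R^n .
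\end{equation}
We write $\partial_i=\partial/\partial y_i$ and $\partial_\theta=\sum_i\theta_i\partial_i$. The derivatives of $w_{jk}$ are third cumulants, up to sign. They vanish wherever $w_{jk}$ does, because $w_{jk}\ge0$. We put $0/0=0$.

\begin{lemma}\label{fisher}
For all $y,\theta\in\R^n$,
$$
\sum_{j<k}\frac{(\partial_\theta w_{jk})^2}{w_{jk}}\le\theta^\top\Sigma\theta .
$$
\end{lemma}

\pf{Proof.} Replacing $\mu$ by $\mu_y$, we may work at $y=0$. Fix $j$ and write the generating polynomial of $\mu$ as $P_0+z_jP_1$, where $P_0$ and $P_1$ depend on $z=(z_k)_{k\ne j}$. The function $f=P_0/P_1$ is homogeneous of degree one and positive on the positive orthant. If all $\im z_k>0$ and $P_1(z)\ne0$, then $\im f(z)\ge0$; otherwise $z_j=-f(z)$ would contradict (\ref{SR}).

We first check that $\nabla^2f(\bm 1)\preceq0$. This is an instance of a known concavity property of hyperbolic polynomials (cf.\ Bauschke et al.\ 2001). For a real vector $v$, the real rational function $g(t)=f(t\bm 1+v)$ has a non-negative imaginary part in the upper half-plane, outside a finite set. Hence its finite poles are real and simple, with negative residues. By homogeneity, as $t\to\infty$,
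$$
g(t)=tf(\bm 1)+v^\top\nabla f(\bm 1)+\frac1{2t}v^\top\nabla^2f(\bm 1)v+O(t^{-2}).
$$
The coefficient of $1/t$ is the sum of the residues, so it is non-positive.

Let $h(y)=\ln f((e^{y_k})_{k\ne j})$, $\pi=\nabla h$ and $J=\nabla^2h(0)$. Homogeneity gives $\sum_k\pi_k=1$ and $J\bm 1=0$. At $y=0$,
$$
J=\diag(\pi)-\pi\pi^\top+\nabla^2f(\bm 1)/f(\bm 1)\preceq\diag(\pi).
$$
If $\xi$ has law $\mu$, then $\bm 1-\xi$ also satisfies (\ref{SR}), because $z\mapsto1/\bar z$ preserves the upper half-plane. Passing to $\bm 1-\xi$ replaces $h(y)$ by $-h(-y)$. This keeps $\pi(0)$ and changes the sign of $J$. Therefore $-\diag(\pi)\preceq J\preceq\diag(\pi)$. Equivalently, $J=\diag(\pi)^{1/2}J_0\diag(\pi)^{1/2}$ with $J_0$ symmetric and $\|J_0\|\le1$. It follows that
\begin{equation}\label{J}
\sum_{k\ne j}\frac{(Jv)_k^2}{\pi_k}\le\sum_{k\ne j}\pi_kv_k^2\qquad\text{for every }v .
\end{equation}

Now $a_j=(1+e^{h-y_j})^{-1}$ and $\Sigma_{jk}=\partial_ka_j$. Thus $w_{jk}=\Sigma_{jj}\pi_k$, where $\Sigma_{jj}=a_j(1-a_j)$. Put $\bar\theta=\sum_{k\ne j}\pi_k\theta_k$ and $v_k=\theta_k-\bar\theta$. Differentiation gives
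$$
\partial_\theta w_{jk}=\Sigma_{jj}\big\{(1-2a_j)(\theta_j-\bar\theta)\pi_k+(Jv)_k\big\}.
$$
We square, divide by $w_{jk}$ and sum over $k$. The cross term vanishes, since $\sum_k(Jv)_k=0$. By (\ref{J}) and $|1-2a_j|\le1$,
$$
\sum_{k\ne j}\frac{(\partial_\theta w_{jk})^2}{w_{jk}}
\le\Sigma_{jj}\Big\{(\theta_j-\bar\theta)^2+\sum_{k\ne j}\pi_kv_k^2\Big\}
=\sum_{k\ne j}w_{jk}(\theta_j-\theta_k)^2 .
$$
Summing over $j$ and using (\ref{lap}) completes the proof.\done

For a positive definite matrix $\Gamma$ and a symmetric matrix $H$, let $\mathcal K_\Gamma(H)$ be the unique solution $K$ of
$$
K\Gamma+\Gamma K=H .
$$
It is symmetric and linear in $H$. This equation describes infinitesimal optimal transport between Gaussian laws (see Takatsu 2011). The next bound involves neither the dimension nor the size of the eigenvalues of $\Gamma$.

\begin{lemma}\label{lyap}
Let $\Gamma=I+\sum_lw_lb_lb_l^\top$, where the sum is finite, $w_l\ge0$, $b_l\in\R^m$ and $\|b_l\|\le2$. Then for every $u\in\R^m$,
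$$
\sum_lw_l\big\|\Gamma^{1/2}\mathcal K_\Gamma(b_lb_l^\top)u\big\|^2\le\frac43\,u^\top(I-\Gamma^{-1})u .
$$
\end{lemma}

\pf{Proof.} Work in an orthonormal basis in which $\Gamma=\diag(\lambda_i)$. The $(i,j)$ entry of $\mathcal K_\Gamma(b_lb_l^\top)$ is $b_{li}b_{lj}/(\lambda_i+\lambda_j)$. With $g_l(s)=b_l^\top(sI+\Gamma)^{-1}u$, we get
$$
\big\|\Gamma^{1/2}\mathcal K_\Gamma(b_lb_l^\top)u\big\|^2=\sum_ib_{li}^2\,\lambda_i\,g_l(\lambda_i)^2\le4\sup_{s>0}s\,g_l(s)^2 .
$$
Since $g_l(\infty)=0$, the Cauchy--Schwarz inequality gives
$$
s\,g_l(s)^2\le s\int_s^\infty\frac{dr}{r^2}\int_s^\infty r^2g_l'(r)^2\,dr\le\int_0^\infty r^2g_l'(r)^2\,dr .
$$
Here $g_l'(r)=-b_l^\top(rI+\Gamma)^{-2}u$. As $\sum_lw_lb_lb_l^\top=\Gamma-I$,
$$
\sum_lw_l\int_0^\infty r^2g_l'(r)^2\,dr=\sum_iu_i^2(\lambda_i-1)\int_0^\infty\frac{r^2\,dr}{(r+\lambda_i)^4}=\frac13\sum_iu_i^2\frac{\lambda_i-1}{\lambda_i}.
$$
The lemma follows.\done

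Next we set up the localization. Let $B$ be a standard Brownian motion in $\R^n$. Put $v_j=\Sigma_{jj}(0)>0$ and $q_j=q_j(t,y)=(\Sigma_{jj}(y)+v_je^{-t})^{-1/2}$. Define $y(t)$ by
$$
dy_j=q_j\,dB_j+q_j^2\big(a_j(y)-\tfrac12\big)\,dt,\qquad y(0)=0 .
$$
On bounded time intervals the coefficients are bounded and Lipschitz in $y$, so there is a unique solution for all $t\ge0$. We write $a_t=a(y(t))$ and $\Sigma_t=\Sigma(y(t))$, and often omit $t$. The quadratic variation of a vector martingale $W$ is the matrix process $[W]$.

\begin{lemma}\label{loc}
The process $a_t$ is a continuous martingale, and it converges almost surely to a random vector $\xi$ with law $\mu$. Moreover $\Sigma_t\to0$ almost surely, and
\begin{equation}\label{dS}
d\Sigma=\sum_iq_i\,\partial_i\Sigma\,dB_i-d[a],\qquad \ep(\Sigma_t)_{jj}\le2v_je^{-t/2}.
\end{equation}
\end{lemma}

\pf{Proof.} For $x\in\{0,1\}^n$ we have $\partial_j\mu_y(x)=(x_j-a_j)\mu_y(x)$ and
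$$
\partial_j^2\mu_y(x)=\big((x_j-a_j)^2-\Sigma_{jj}\big)\mu_y(x)=(1-2a_j)(x_j-a_j)\mu_y(x).
$$
So the drift terms in It\^o's formula cancel, and each $\mu_{y(t)}(x)$ is a bounded martingale. Hence $a_t$ and the second moment matrix $\Sigma_t+a_ta_t^\top$ are martingales, which gives the equation for $\Sigma$. Also $da_j=\sum_iq_i\Sigma_{ji}\,dB_i$. Therefore $s_j(t)=\ep(\Sigma_t)_{jj}$ satisfies
$$
s_j'(t)\le-\ep\frac{(\Sigma_t)_{jj}^2}{(\Sigma_t)_{jj}+v_je^{-t}}\le-s_j(t)+v_je^{-t}.
$$
Thus $s_j(t)\le v_j(1+t)e^{-t}\le2v_je^{-t/2}$. The measures $\mu_{y(t)}$ converge almost surely. Their limit has zero variances, so it is a point mass at some random $\xi$. The martingale property gives $\pr(\xi=x)=\mu(x)$.\done

We can now prove the coupling inequality. Note that one coupling serves for all directions $u$ and all orders $p$.

\begin{theorem}\label{coup}
Let $X=(X_1,\ldots,X_n)$ be strongly Rayleigh, and let $c_1,\ldots,c_n\in\R^m$ satisfy $\|c_j\|\le1$. There is a coupling of $X$ with a Gaussian vector $Y$, having the same mean and covariance, such that for all $u\in\R^m$ and $p\ge2$,
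\begin{equation}\label{coupp}
\Big\|\sum_{j=1}^nu^\top c_j\,(X_j-Y_j)\Big\|_p\le C\|u\|\sqrt p\,\big(p+\log V(u)\big).
\end{equation}
Here $V(u)$ is the sum of $\ep X_j$ over those $j$ for which $u^\top c_j\ne0$.
\end{theorem}

\pf{Proof.} It is enough to treat vectors in $\{0,1\}^n$. Indeed, for sums over disjoint sets we repeat each $c_j$ on the corresponding set, and use the zero vector elsewhere. For a limit of such vectors the couplings are tight, and Fatou's lemma gives (\ref{coupp}) for any weak limit point.

By Lemma \ref{bbl} we may add coordinates, with $c_j=0$, so that the sum is constant. We then delete the constant coordinates. So we may take $X=\xi$ as in Lemma \ref{loc}. Let $A$ be the matrix with columns $c_j$, and put
$$
W_t=A(a_t-a_0),\qquad\Gamma_t=I+A\Sigma_tA^\top .
$$
Then $W$ is a bounded martingale, $W_\infty=A(\xi-\ep\xi)$ and $\Gamma_\infty=I$.

\smallskip\noindent\emph{Step 1: the fluctuations of $\Gamma$.} Label the pairs $j<k$ by one index $l$, and put $b_l=c_j-c_k$. By (\ref{lap}), $\Gamma=I+\sum_lw_lb_lb_l^\top$. By (\ref{dS}),
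\begin{equation}\label{dG}
d\Gamma=\sum_iH_i\,dB_i-d[W],\qquad H_i=\sum_l\gamma_{li}\sqrt{w_l}\,b_lb_l^\top,\qquad\gamma_{li}=\frac{q_i\,\partial_iw_l}{\sqrt{w_l}} .
\end{equation}
For $x\in\R^n$, apply Lemma \ref{fisher} and (\ref{lap}) with $\theta_i=q_ix_i$. This gives
$$
\|\gamma x\|^2\le2\sum_i\Sigma_{ii}q_i^2x_i^2\le2\|x\|^2,
$$
so $\|\gamma^\top\|^2\le2$. Define
$$
K_i=\mathcal K_\Gamma(H_i),\qquad\Psi=\sum_iK_i\Gamma K_i .
$$
We have $\Gamma^{1/2}K_iu=\sum_l\gamma_{li}\sqrt{w_l}\,\Gamma^{1/2}\mathcal K_\Gamma(b_lb_l^\top)u$. Using the bound for $\gamma^\top$ in each of the $m$ coordinates, and then Lemma \ref{lyap}, we obtain
$$
u^\top\Psi u=\sum_i\|\Gamma^{1/2}K_iu\|^2\le2\sum_lw_l\big\|\Gamma^{1/2}\mathcal K_\Gamma(b_lb_l^\top)u\big\|^2\le\frac83\,u^\top(I-\Gamma^{-1})u .
$$
Since $\Gamma\succeq I$, it follows that
\begin{equation}\label{Psi}
\sum_iK_i^2\preceq\Psi,\qquad\Psi\preceq3I,\qquad\Psi\preceq3A\Sigma A^\top .
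\end{equation}

\smallskip\noindent\emph{Step 2: a matrix which cancels these fluctuations.} Let $L$ solve the linear equation
$$
dL=L\Big(-\sum_iK_i\,dB_i+\Phi\,dt\Big),\qquad L_0=I,\qquad\Phi=\sum_iK_i^2+\tfrac12\Psi\Gamma^{-1}.
$$
Its coefficients are bounded by (\ref{Psi}). Since $H_i=K_i\Gamma+\Gamma K_i$, we have $\Phi\Gamma-\sum_iK_iH_i=-\frac12\Psi$. So It\^o's formula and (\ref{dG}) give
\begin{equation}\label{LG}
d(L\Gamma)=L\Big(\sum_i\Gamma K_i\,dB_i-\tfrac12\Psi\,dt-d[W]\Big).
\end{equation}
Apply It\^o's formula again, to the product of $L\Gamma$ and $L^\top$. The martingale terms cancel, and
$$
d(L\Gamma L^\top)=L\Big\{\Big(-\tfrac12\Psi+\Gamma\Phi^\top-\Gamma\sum_iK_i^2\Big)dt-d[W]\Big\}L^\top=-L\,d[W]\,L^\top .
$$
Thus
\begin{equation}\label{cons}
L_t\Gamma_tL_t^\top+\int_0^tL\,d[W]\,L^\top=\Gamma_0\qquad\text{for all }t .
\end{equation}
In particular $\|L_t\|^2\le\|\Gamma_0\|$. By (\ref{Psi}) and (\ref{dS}), $\ep\int_0^\infty\operatorname{tr}\Psi\,dt<\infty$. Hence both the martingale part and the drift of $L$ converge. So $L_\infty$ exists, and (\ref{cons}) holds at $t=\infty$.

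Let $G$ be a standard Gaussian vector in $\R^m$, independent of $B$, and define
$$
Z=\int_0^\infty L\,dW+L_\infty G .
$$
For $\theta\in\R^m$ let $M_t=\theta^\top\int_0^tL\,dW$. By (\ref{cons}), $[M]_\infty+\|L_\infty^\top\theta\|^2=\theta^\top\Gamma_0\theta$, and $\exp(\mathrm iM+\frac12[M])$ is a bounded martingale. Integrating first over $G$, we find
$$
\ep e^{\mathrm i\theta^\top Z}=e^{-\theta^\top\Gamma_0\theta/2}\,\ep e^{\mathrm iM_\infty+[M]_\infty/2}=e^{-\theta^\top\Gamma_0\theta/2}.
$$
So $Z$ is exactly Gaussian, with covariance $I+A\Sigma_0A^\top$. On an enlarged space we can therefore write $Z=A(Y-a_0)+G'$, where $Y\sim N(a_0,\Sigma_0)$ and $G'\sim N(0,I)$. This defines the coupling, and
\begin{equation}\label{diff}
A(\xi-Y)=(W_\infty+G-Z)-G+G' .
\end{equation}

\smallskip\noindent\emph{Step 3: an equation for the error.} Fix a unit vector $u$ and put $\delta_t=(L_t^\top-I)u$. Then
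\begin{equation}\label{err}
u^\top(Z-W_\infty-G)=\int_0^\infty\delta^\top dW+\delta_\infty^\top G .
\end{equation}
Both terms are controlled by the non-negative process
$$
R_t=\delta_t^\top\Gamma_t\delta_t+\int_0^t\delta^\top d[W]\,\delta .
$$
Expanding the squares and using (\ref{cons}), we get
$$
R_t=u^\top\Gamma_0u-2u^\top\Big(L_t\Gamma_t+\int_0^tL\,d[W]\Big)u+u^\top(\Gamma_t+[W]_t)u .
$$
Now use (\ref{LG}), (\ref{dG}) and $u^\top H_iu=2u^\top\Gamma K_iu$. The result is
\begin{equation}\label{dR}
dR=-2\sum_i\delta^\top\Gamma K_iu\,dB_i+(u+\delta)^\top\Psi u\,dt,\qquad R_0=0 .
\end{equation}
Put $\kappa_t=(u^\top\Psi_tu)^{1/2}$. By (\ref{Psi}), $\kappa\le\sqrt3$ and $\|\Psi u\|\le\sqrt3\,\kappa$. Also $\|\delta\|^2\le\delta^\top\Gamma\delta\le R$. So the drift in (\ref{dR}) is at most $\sqrt3\,\kappa(1+\sqrt R)$. The quadratic variation of the martingale part grows at a rate of at most
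$$
4\,\delta^\top\Gamma\delta\sum_i\|\Gamma^{1/2}K_iu\|^2\le4R\kappa^2\le4\sqrt3\,R\kappa .
$$

\smallskip\noindent\emph{Step 4: moments.} Let $V=V(u)$, $Q=p+\log V$ and $\Lambda=\int_0^\infty\kappa_t\,dt$. By (\ref{Psi}), (\ref{lap}), (\ref{dS}) and $v_j\le\ep\xi_j$,
$$
\ep\kappa_t^2\le6\sum_j(u^\top c_j)^2\,\ep(\Sigma_t)_{jj}\le12Ve^{-t/2}.
$$
Since $\kappa_t^2\le3$, Minkowski's inequality yields
$$
\|\Lambda\|_{2p}\le\sqrt3\int_0^\infty\min\big\{1,(4Ve^{-t/2})^{1/(2p)}\big\}\,dt\le CQ .
$$
Let $R^*=\sup_tR_t$ and $\rho=\|R^*\|_p$. This is finite, because $R_t\le2u^\top(\Gamma_0+\Gamma_t+[W]_t)u$ by (\ref{cons}), $\Gamma$ is bounded, and $W$ is a bounded martingale. We use the inequality
\begin{equation}\label{bdg}
\big\|\sup_t|M_t|\big\|_p\le C\sqrt p\,\big\|[M]_\infty^{1/2}\big\|_p,\qquad p\ge2,
\end{equation}
which holds for every continuous local martingale with $M_0=0$ (Barlow and Yor 1982). From Step 3, (\ref{bdg}) and H\"older's inequality,
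$$
\rho\le C\|\Lambda\|_p+C\rho^{1/2}\|\Lambda\|_{2p}+C\big(p\,\rho\,\|\Lambda\|_p\big)^{1/2}\le CQ+CQ\rho^{1/2}.
$$
Hence $\rho\le CQ^2$. The integral in (\ref{err}) has quadratic variation at most $R^*$. Given $B$, the other term is a centered normal variable with variance at most $R^*$. So both have $L^p$ norm at most $C\sqrt p\,Q$. Finally $\|u^\top G\|_p=\|u^\top G'\|_p\le\sqrt p$, and (\ref{coupp}) follows from (\ref{diff}).\done

An exponential inequality for the maximum error follows at once.

\begin{theorem}\label{expo}
In the coupling of Theorem \ref{coup}, let $V=\sum_j\ep X_j$. For any $u_1,\ldots,u_M\in\R^m$ of norm at most $U$, and any $x\ge0$,
$$
\pr\Big(\max_{l\le M}\Big|\sum_{j=1}^nu_l^\top c_j\,(X_j-Y_j)\Big|>CU(x+\log M+\log V)^{3/2}\Big)\le e^{-x}.
$$
\end{theorem}

\pf{Proof.} A random variable exceeds $e$ times its $L^p$ norm with probability at most $e^{-p}$. Take $p=x+\log M+\log V$ in (\ref{coupp}) and sum over $l$.\done

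\section{Proofs of the strong approximations and the laws of the logarithm}

Three further lemmas are required. The first is a standard approximation.

\begin{lemma}\label{dpp}
Consider a determinantal point process on $\R^d$ with a self-adjoint kernel $0\le K\le I$. Let $D_1,\ldots,D_n$ be disjoint Borel sets, each containing a finite expected number of points. Then the numbers of points in these sets form a strongly Rayleigh vector.
\end{lemma}

\pf{Proof.} Restrict $K$ to $\bigcup_iD_i$, where it has finite trace. Choose an orthonormal basis in each $L^2(D_i)$, and let $K_r$ be the compression of $K$ to the span of the first $r$ elements of all these bases. The matrix of $K_r$ defines a determinantal vector of zeros and ones, which satisfies (\ref{SR}) (Borcea, Br\"and\'en and Liggett 2009, Proposition 3.5). Its sums over the $n$ groups of coordinates have the generating function $\det(I+\sum_i(z_i-1)1_{D_i}K_r)$. Since $K_r\to K$ in trace norm, these functions converge locally uniformly on $\mathbb C^n$ to the generating function of the numbers of points. This gives convergence in distribution and of all moments.\done

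The second is a form of the dyadic factorization used in discrepancy theory (cf.\ Matou\v sek, Nikolov and Talwar 2020).

\begin{lemma}\label{fact}
There are vectors $c_{\bm k}$ and $u_{\bm n}$ in a Hilbert space, indexed by $\N^d$, such that $\|c_{\bm k}\|=1$, $\|u_{\bm n}\|\le4^d\prod_s\log n_s$ and $u_{\bm n}^\top c_{\bm k}=1\{\bm k\le\bm n\}$.
\end{lemma}

\pf{Proof.} By taking tensor products we may assume $d=1$. For $r\ge0$ let $D_r=\{2^r,\ldots,2^{r+1}-1\}$. Let $\mathcal I_r$ consist of its dyadic subintervals, including the singletons and $D_r$ itself. Put $r(I)=r$ for $I\in\mathcal I_r$, and take orthonormal vectors $e_I$.

Each $k\in D_r$ belongs to exactly $r+1$ of the intervals, so $c_k=(r+1)^{-1/2}\sum_{I\ni k}e_I$ is a unit vector. For $n\in D_r$, the set $\{1,\ldots,n\}$ is the disjoint union of $D_0,\ldots,D_{r-1}$ and at most $r+1$ members of $\mathcal I_r$. Let $u_n$ be the sum of $(r(I)+1)^{1/2}e_I$ over these intervals. Then $u_n^\top c_k=1\{k\le n\}$ and $\|u_n\|\le\sqrt2\,(r+1)\le4\log n$.\done

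The third estimates the variance of the sum between two cubes.

\begin{lemma}\label{shell}
Let a field on $\N^d$ be weakly stationary and not constant, with covariances $\Upsilon(\bm j)\le0$ for $\bm j\ne\bm 0$. Let $U_N$ be its centered sum over $\{1,\ldots,N\}^d$. Put $V_N=\ep U_N^2$, $\phi(N)=V_N/N^{d-1}$ and $\Delta(N,h)=\ep(U_{N+h}-U_N)^2$. Then $\phi$ is non-decreasing, and
\begin{equation}\label{sa}
\Delta(N,h)\le C_dN^{d-1}\phi(h),\qquad1\le h\le N .
\end{equation}
If $\phi$ is slowly varying and $0<\epsilon<1$, then also
\begin{align}
\max_{h\le\epsilon N}\Delta(N,h)&\le(1+C_d\epsilon)V_N&&\text{for all large }N,\label{sb}\\
\Delta(N,h)&\ge(1-o(1))N^{d-1}\phi(h)&&\text{as }h\to\infty,\ h/N\to0.\label{sc}
\end{align}
\end{lemma}

\pf{Proof.} Put $w(\bm j)=-\Upsilon(\bm j)$; sums involving $w$ run over $\mathbb Z^d\setminus\{\bm 0\}$. Write $|\bm j|_1$ and $|\bm j|_\infty$ for the usual norms. Monotone convergence gives $\sigma^2:=\Upsilon(\bm 0)-\sum w(\bm j)=\lim V_N/N^d\ge0$. The variance of the sum over a finite set $E$ is
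\begin{equation}\label{varE}
\sigma^2\#E+\sum w(\bm j)D_E(\bm j),\qquad D_E(\bm j)=\#\{\bm k\in E:\bm k+\bm j\notin E\}.
\end{equation}
For a cube this reads
\begin{equation}\label{phi}
\phi(N)=\sigma^2N+\sum w(\bm j)g_N(\bm j),\qquad g_N(\bm j)=N\Big\{1-\prod_{s=1}^d\Big(1-\frac{|j_s|}N\Big)_+\Big\}.
\end{equation}
The function $x\mapsto1-\prod_s(1-|j_s|x)_+$ is concave on $[0,\infty)$ and vanishes at $0$. So $g_N(\bm j)$ increases to $|\bm j|_1$ as $N\to\infty$, and $\phi$ is non-decreasing. Moreover
\begin{equation}\label{g}
|\bm j|_\infty\wedge N\le g_N(\bm j)\le|\bm j|_1\wedge N .
\end{equation}

Let $E$ be the difference of the cubes with sides $N+h$ and $N$, where $h\le N$. It is the union of the $d$ slabs of the larger cube on which one coordinate exceeds $N$. Counting the points which leave each slab, we get
\begin{equation}\label{Dup}
D_E(\bm j)\le\Big(1+\frac{dh}N\Big)(N+h)^{d-1}|\bm j|_1,\qquad D_E(\bm j)\le\#E\le dh(N+h)^{d-1}.
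\end{equation}
Now (\ref{sa}) follows from (\ref{varE})--(\ref{Dup}).

For a lower bound, let $|\bm j|_\infty\le h$. For each $s$, consider the points $\bm k$ with $k_s\in(N,N+h]$ and $k_s+j_s\notin(N,N+h]$ whose other coordinates lie in $[1,N-h]$. These $d$ sets are disjoint, and their points all leave $E$. Hence
\begin{equation}\label{Dlow}
D_E(\bm j)\ge(N-h)^{d-1}|\bm j|_1\qquad\text{if }|\bm j|_\infty\le h .
\end{equation}

Suppose that $\phi$ is slowly varying, so that $\sigma=0$. Put
$$
\tau(N)=\sum_{|\bm j|_\infty>N}w(\bm j),\qquad\psi(N)=\sum_{|\bm j|_\infty\le N}|\bm j|_1w(\bm j).
$$
By (\ref{phi}), $N\tau(2N)\le\phi(2N)-\phi(N)$, and so $N\tau(N)=o(\phi(N))$. By (\ref{g}), $\phi(N)\le\psi(N)+N\tau(N)$. For an integer $M>d$ and $|\bm j|_\infty\le N$, Bonferroni's inequality gives $g_{MN}(\bm j)\ge(1-d/M)|\bm j|_1$. Thus $(1-d/M)\psi(N)\le\phi(MN)$, and we conclude that $\psi(N)\sim\phi(N)$.

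For $h\le\epsilon N$, (\ref{Dup}) now gives
$$
\Delta(N,h)\le(1+C_d\epsilon)N^{d-1}\psi(N)+C_dN^d\tau(N),
$$
which proves (\ref{sb}). Finally (\ref{Dlow}) gives $\Delta(N,h)\ge(N-h)^{d-1}\psi(h)$, which proves (\ref{sc}).\done

We shall use three standard facts about a separable centered Gaussian process $G$ (Adler and Taylor 2007, Chapters 1 and 2).
\begin{itemize}
\item[(G1)] (Dudley) If the index set lies in $[0,1]^d$ and $\ep(G_t-G_{t'})^2\le v\|t-t'\|^\eta$ with $\eta>0$, then $G$ has a continuous version and $\ep\sup|G_t-G_{t'}|\le C_{d,\eta}\sqrt v$.
\item[(G2)] (Borell) If $G$ is bounded and all its variances are at most $v$, then $\pr(|\sup G-\ep\sup G|>x)\le2e^{-x^2/(2v)}$.
\item[(G3)] (Sudakov--Fernique) $\ep\sup G$ does not decrease when the variances of all increments are increased.
\end{itemize}

\pf{Proof of Theorem \ref{main}:} Apply Theorem \ref{coup} to $\{X_{\bm k};\bm k\le N\bm 1\}$ and the vectors of Lemma \ref{fact}. Only a finite-dimensional subspace is involved. For $\bm n\le N\bm 1$ we have $V(u_{\bm n})=\ep S_{\bm n}$, so we obtain a coupling in which (\ref{mainp}) holds for these $\bm n$ and all $p\ge2$.

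The two marginal laws are consistent in $N$. Hence all finite-dimensional laws of the couplings converge along a subsequence. The limit is a coupling of the infinite fields, and it satisfies (\ref{mainp}) by Fatou's lemma.

If the means are bounded, take $p=2\log|\bm n|$. Markov's inequality gives
$$
\pr\big(|S_{\bm n}-T_{\bm n}|>C'(\log|\bm n|)^{d+3/2}\big)\le|\bm n|^{-2},
$$
with $C'$ independent of $\bm n$. This is summable over $\N^d$, and the Borel--Cantelli lemma gives (\ref{mainas}).\done

\pf{Proof of Theorem \ref{cont}:} Let $\nu$ be the intensity measure. It has mass $n$, and its marginal distribution functions $F_1,\ldots,F_d$ are continuous. Cut each axis into $M=\lceil n\rceil$ intervals so that every corresponding slab has $\nu$-measure at most $1$. The numbers of points in the $M^d$ resulting cells are strongly Rayleigh by Lemma \ref{dpp}. Theorem \ref{expo} and Lemma \ref{fact} give a coupling in which the asserted bound holds for the maximum over the corners of the cells. Here corners may have infinite coordinates.

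For a bounded real function $f$, the sum of $f$ over the points has variance $\int f^2d\nu-\operatorname{tr}(fKfK)\le\int f^2d\nu$. So a Gaussian field with the mean and covariance of $S$ satisfies
$$
\Var\big(T(\bm t)-T(\bm t')\big)\le\sum_s|F_s(t_s)-F_s(t_s')| .
$$
By (G1), in the coordinates $F_s(t_s)$, it has a continuous version. We sample this version conditionally on the values already constructed at the corners.

Within one cell each $F_s$ varies by at most $1$, and $\ep T$ by at most $d$. By (G1) and (G2), the oscillation of $T$ in the cell exceeds $C_d(1+\sqrt z)$ with probability at most $e^{-z}$. The oscillation of $S$ is at most the number of points in the $d$ slabs through the cell. The number $\zeta$ of points in a slab $D$ satisfies
$$
\ep e^\zeta=\det\big(I+(e-1)1_DK1_D\big)\le e^{e-1}.
$$
A union bound now shows that all these oscillations are at most $C_d(x+\log n)$, except with probability $e^{-x}$. Replacing $x$ by $x+\ln2$ completes the proof.\done

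\pf{Proof of Theorem \ref{lil}:} In both cases $V_N$ grows at least like a positive power of $N$. By (\ref{mainas}) it suffices to treat the Gaussian sequence $U_N=T_{N\bm 1}-\ep T_{N\bm 1}$, to which Lemma \ref{shell} applies.

Fix $0<\epsilon<1/2$ and put
$$
U_N^*=\max\{U_k:N\le k\le(1+\epsilon)N\}.
$$
For large $N$, the variances and the normalizing constants change by a factor of at most $1+C_d\epsilon$ over this window. Take $N_0$ large and $N_{l+1}=\lfloor(1+\epsilon)N_l\rfloor$. This sequence grows geometrically, and its windows cover all large integers.

\smallskip
(i) The function $\phi$ is regularly varying with index $2\eta:=\alpha-d+1>0$. By (\ref{sa}) and Potter's bound, $\Delta(N,h)=O(V_N(h/N)^\eta)$ uniformly in $1\le h\le N$. So (G1) gives $\ep U_N^*=O(V_N^{1/2})$. By (G2), for large $N$,
$$
\pr\big(U_N^*>(1+C_d\epsilon)(2V_N\log\log N)^{1/2}\big)\le2(\log N)^{-1-\epsilon}.
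$$
This is summable along $N_l$. Letting $\epsilon\to0$, we see that the upper limit is at most $1$, both for $U_N$ and for $-U_N$.

For the lower bound take a large integer $M$ and put $\zeta_l=U_{M^l}-U_{M^{l-1}}$. These are sums over disjoint sets, so they are jointly normal with non-positive covariances. Hence the events
$$
\big\{\zeta_l>(1-\epsilon)\|\zeta_l\|_2(2\ln l)^{1/2}\big\}
$$
are pairwise non-positively correlated. Their probabilities have an infinite sum, so by Chebyshev's inequality infinitely many of them occur almost surely. For large $l$ we have $\|\zeta_l\|_2\ge(1-2M^{-\alpha/2})V_{M^l}^{1/2}$. Together with the upper bound for $-U_{M^{l-1}}$, this shows that the upper limit is at least
$$
(1-\epsilon)(1-2M^{-\alpha/2})-M^{-\alpha/2}.
$$
Let $M\to\infty$ and $\epsilon\to0$.

\smallskip
(ii) Put $t_N=(V_N\log N)^{1/2}$. By (G2),
$$
\pr\big(|U_N^*-\ep U_N^*|>\epsilon t_N\big)\le2N^{-\epsilon^2/C_d}
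$$
for large $N$, which is summable along $N_l$. It is therefore enough to prove that
\begin{equation}\label{mean}
1\le\liminf_{N\to\infty}\frac{\ep U_N^*}{t_N}\le\limsup_{N\to\infty}\frac{\ep U_N^*}{t_N}\le1+C_d\epsilon .
\end{equation}
By (\ref{sb}), all increments within the window have variance at most $v=(1+C_d\epsilon)V_N$. Use (G3) to compare with at most $N$ independent $N(0,v/2)$ variables. This gives $\ep U_N^*\le(v\ln N)^{1/2}$, and the upper bound in (\ref{mean}) follows.

For the lower bound fix an integer $r\ge2$, and put $M=\lfloor N^{1/(r+1)}\rfloor$. Consider the integers
$$
k=N+\sum_{i=1}^{r-1}m_iM^i,\qquad m_i\in\{0,1,\ldots,\lfloor M/2\rfloor\}.
$$
They lie within $M^r=o(N)$ of $N$. If the highest digit at which $k$ and $k'$ differ is the $i$th, then $|k-k'|\ge M^i/4$ once $M\ge3$. By (\ref{sc}) and $\beta\le1$, for large $N$,
$$
\ep(U_k-U_{k'})^2\ge(1-o(1))\Big(\frac i{r+1}\Big)^\beta V_N\ge\frac{iV_N}{r+2}.
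$$
Attach to each string $(m_{r-1},\ldots,m_i)$ an independent centered normal variable of variance $V_N/(2r+4)$. Let $G_k$ be the sum of the $r-1$ variables attached to the strings of leading digits of $k$. For $k,k'$ as above, $\ep(G_k-G_{k'})^2=iV_N/(r+2)$. So (G3) gives $\ep U_N^*\ge\ep\max_kG_k$.

Choose the digits one at a time, starting with the highest, so as to maximize the next summand. This yields
$$
\ep\max_kG_k\ge(1-o(1))(r-1)\Big(\frac{V_N\ln M}{r+2}\Big)^{1/2}\ge(1-o(1))\frac{r-1}{r+2}\,t_N .
$$
Letting $r\to\infty$ proves (\ref{mean}), and the theorem follows.\done

\section*{References}
{\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=1pt\parsep=0pt}
\item Adler, R. J. and Taylor, J. E. (2007). \emph{Random Fields and Geometry}. Springer.
\item Balan, R. M. (2005). A strong invariance principle for associated random fields. \emph{Ann. Probab.} 33, 823--840.
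\item Barlow, M. T. and Yor, M. (1982). Semi-martingale inequalities via the Garsia--Rodemich--Rumsey lemma, and applications to local times. \emph{J. Funct. Anal.} 49, 198--229.
\item Bauschke, H. H., G\"uler, O., Lewis, A. S. and Sendov, H. S. (2001). Hyperbolic polynomials and convex analysis. \emph{Canad. J. Math.} 53, 470--488.
\item Borcea, J., Br\"and\'en, P. and Liggett, T. M. (2009). Negative dependence and the geometry of polynomials. \emph{J. Amer. Math. Soc.} 22, 521--567.
\item Bulinski, A. and Shashkin, A. (2006). Strong invariance principle for dependent random fields. arXiv:math/0608237.
\item Burton, R. and Pemantle, R. (1993). Local characteristics, entropy and limit theorems for spanning trees and domino tilings via transfer-impedances. \emph{Ann. Probab.} 21, 1329--1371.
\item Cs\"org\H o, M. and R\'ev\'esz, P. (1981). \emph{Strong Approximations in Probability and Statistics}. Academic Press.
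\item Dedecker, J., Merlev\`ede, F. and Rio, E. (2014). Strong approximation of the empirical distribution function for absolutely regular sequences in $\R^d$. \emph{Electron. J. Probab.} 19, no.~9.
\item Eldan, R. (2013). Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.} 23, 532--569.
\item Eldan, R., Mikulincer, D. and Zhai, A. (2020). The CLT in high dimensions: quantitative bounds via martingale embedding. \emph{Ann. Probab.} 48, 2494--2524.
\item Eldan, R. and Shamir, O. (2022). Log concavity and concentration of Lipschitz functions on the Boolean hypercube. \emph{J. Funct. Anal.} 282. arXiv:2007.13108.
\item Ghosh, S., Liggett, T. M. and Pemantle, R. (2017). Multivariate CLT follows from strong Rayleigh property. \emph{Proc. ANALCO 2017}. arXiv:1607.03036.
\item Joag-Dev, K. and Proschan, F. (1983). Negative association of random variables, with applications. \emph{Ann. Statist.} 11, 286--295.
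\item Koml\'os, J., Major, P. and Tusn\'ady, G. (1975, 1976). An approximation of partial sums of independent RV's, and the sample DF, I and II. \emph{Z. Wahrsch. Verw. Gebiete} 32, 111--131 and 34, 33--58.
\item Matou\v sek, J., Nikolov, A. and Talwar, K. (2020). Factorization norms and hereditary discrepancy. \emph{Int. Math. Res. Not.} 2020, 751--780.
\item Michelen, M. and Sahasrabudhe, J. (2019). Central limit theorems and the geometry of polynomials. arXiv:1908.09020.
\item Pemantle, R. (2000). Towards a theory of negative dependence. \emph{J. Math. Phys.} 41, 1371--1390.
\item Pemantle, R. and Peres, Y. (2014). Concentration of Lipschitz functionals of determinantal and other strong Rayleigh measures. \emph{Combin. Probab. Comput.} 23, 140--160.
\item Rio, E. (1993). Strong approximation for set-indexed partial sum processes via KMT constructions I. \emph{Ann. Probab.} 21, 759--790.
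\item Shao, Q.-M. and Su, C. (1999). The law of the iterated logarithm for negatively associated random variables. \emph{Stochastic Process. Appl.} 83, 139--148.
\item Soshnikov, A. (2002). Gaussian limit for determinantal random point fields. \emph{Ann. Probab.} 30, 171--187.
\item Takatsu, A. (2011). Wasserstein geometry of Gaussian measures. \emph{Osaka J. Math.} 48, 1005--1026.
\item Tusn\'ady, G. (1977). A remark on the approximation of the sample DF in the multidimensional case. \emph{Period. Math. Hungar.} 8, 53--55.
\item Zhang, L.-X. (2006). Maximal inequalities and a law of the iterated logarithm for negatively associated random fields. arXiv preprint.
\end{list}}

\end{document}
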